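\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dd}{i\partial\bar{\partial}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\title[The log canonical case]{K\"ahler-Einstein metrics on surfaces with cone singularities along arbitrary curves: the log canonical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotics of the K\"ahler-Einstein metric of every canonically polarized log canonical surface pair along its entire non-klt locus. The boundary may have any real coefficients and any singularities. The metric tensor converges, uniformly up to the conical curves and exponentially in the distance, to explicit models built from constant curvature cone metrics on curves and from the solution of a finite system of algebraic equations. For lines through the origin of \(\C^2\), this gives the cuspidal models asked for by de Borbon and Edwards.
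\end{abstract}

\maketitle

\section{Introduction}

Let \((X,\Delta)\) be a projective log canonical pair with \(K_X+\Delta\) ample. Berman and Guenancia \cite{BG} showed that it carries a unique K\"ahler-Einstein metric \(\omega\) of full volume, with \(\Ric(\omega)=-\omega+[\Delta]\), and they raised the problem of finding local models for it. Where \(\Delta\) has simple normal crossings, the models are products of cones and cusps \cite{Ko,TY,G,GP,GW}. Beyond that, the basic example is a weighted configuration of lines through the origin of \(\C^2\). For klt weights, Calabi-Yau metrics were constructed by de Borbon and Spotti \cite{dBS} in the stable range and by de Borbon and Edwards \cite{dBE} in the unstable range. The latter authors ask for models when the weights are log canonical but not klt \cite[Section 6.1]{dBE}. We solve this problem for all surface pairs, and we prove that the models describe the global metric \(\omega\).

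From now on \(X\) is a surface and \(\Delta\) is an effective \(\R\)-divisor. Fix a dlt modification \(\pi:Y\to X\), so that
\[K_Y+D+B=\pi^*(K_X+\Delta).\]
Here \(B\) has coefficients in \((0,1)\), and the reduced curve \(D\) is the preimage of the non-klt locus. The map \(\pi\) is an isomorphism off \(D\), and the components of \(D\) are smooth. There are two kinds of points on \(D\), see \cite[Chapters 1--4]{Kol}.
\begin{itemize}
\item At a \emph{node}, two components \(E=\{z=0\}\) and \(E'=\{w=0\}\) cross at a smooth point of \(Y\) that is not on \(B\).
\item At any other point there is an orbifold chart \(\C^2/\mathbf{Z}_m\), with a diagonal action, in which \(D=\{z=0\}\) and
\[B=\sum_j\mu_j\{w=a_j(z)\},\qquad \mu:=\sum_j\mu_j<1 .\]
The \(a_j\) are distinct Puiseux series vanishing at \(0\), and we list all their conjugates. We always include \(a_0=0\), with weight zero if it is not a branch of \(B\).
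\end{itemize}
A component \(E\) of \(D\) has \emph{type} \(0\) if \(\pi\) does not contract it. A contracted component has type \(1\) if it contains no node, and type \(2\) otherwise. Put \(\lambda_E=0\) in type \(0\). In type \(2\), define \(\lambda_E>0\) by the system
\begin{equation}\label{eq:lambda}
\sum_{\text{nodes } p\in E\cap E'}\sqrt{1+4\lambda_E\lambda_{E'}}=-2(E\cdot E)\,\lambda_E ,
\end{equation}
where the sum runs over all the nodes on \(E\). It has a unique solution (Lemma \ref{lem:lambda}).

Let \(\sigma_E\) be the following metric on \(E\) minus its nodes, with cone angle \(2\pi(1-\mu)/m\) at each point. In type \(0\) it is hyperbolic, with cusps at the nodes. In type \(1\) it is flat, of area \(-6\pi E\cdot E\). In type \(2\) it is flat, with a cylindrical end \(\lambda_E^{-2}|dw/w|^2\) at each node. Throughout, \(|\eta|^2=i\eta\wedge\bar\eta\) for a \((1,0)\)-form \(\eta\), and
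\[t=-\log|z|^2,\qquad t'=-\log|w|^2 .\]

\begin{theorem}\label{thm:main}
There is \(\alpha>0\) such that every \(p\in D\) has a chart as above in which the following holds.
\begin{enumerate}
\item[(a)] Suppose that \(p\) is not a node and lies on a component \(E\) of type \(k\). Write \(\sigma_E=e^{u(w)}|w|^{-2\mu}|dw|^2\). Then
\[\omega=\bigl(1+O(t^{-\alpha})\bigr)\left(\frac{k+2}{t^2}\Bigl|\frac{dz}{z}\Bigr|^2+\frac{e^{u(w)}}{t^k}\,\frac{|d(w-a_j(z))|^2}{\prod_l|w-a_l(z)|^{2\mu_l}}\right),\]
where at each point \(j\) is an index that minimizes \(|w-a_j(z)|\).
\item[(b)] Suppose that \(p\in E\cap E'\) is a node. Then
\[\omega=\bigl(1+O((t+t')^{-\alpha})\bigr)\,(-2\,\dd\log Q),\]
where \(Q=\lambda_Et^2+\sqrt{1+4\lambda_E\lambda_{E'}}\;tt'+\lambda_{E'}t'^2\).
\end{enumerate}
\end{theorem}

The notation \(g'=(1+O(\delta))g\) means that \(-C\delta g\le g'-g\le C\delta g\). The estimates hold on the complement of the divisors, with constants that are uniform up to \(B\). The distance from a fixed point is comparable to \(\log t\) in (a) and to \(\log(t+t')\) in (b), so the convergence is exponential in the distance. The theorem applies to the normalization of any stable surface, with its conductor. It makes no claim about singular points in the klt locus.

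In (a), the branches of \(B\) collide into one cone of angle \(2\pi(1-\mu)\) in the chart as \(z\to0\). This is the mechanism found in \cite{dBE} for unstable lines, now taking place along a cusp. In (b), the model is locally isometric to the bidisc. For a cycle of rational curves, \eqref{eq:lambda} describes the Hilbert modular cusps of \cite{Hi}.

Several cases were known. For smooth \(X\) and reduced normal crossing \(\Delta\) there are precise asymptotics \cite{Sch,RZ}. Guenancia and Wu \cite{GW} proved quasi-isometry to the cone-cusp model on the normal crossing locus of any pair. When the coefficients have the form \(1-1/m\), the cusps can be uniformized, and this was exploited by Kobayashi, Nakamura and Sakai \cite{KNS,Ko2}. Without boundary, convergence to locally symmetric models at isolated singularities is due to Datar, Fu and Song \cite{DFS}, with sharp rates for complex hyperbolic cusps in \cite{FHJ}. For general pairs in all dimensions, Fu and Song \cite{FS} recently proved that the metric completion is an RCD space and that the non-klt locus lies at infinite distance. In the generality of Theorem \ref{thm:main} the ends collapse, and passing to local covers does not give bounded geometry.

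Specializing to lines gives the answer to the question in \cite{dBE}.

\begin{corollary}\label{cor:lines}
Suppose that \((X,\Delta)\) is locally \((\C^2,\sum_{j=1}^d\mu_jL_j)\), where \(d\ge3\), all \(\mu_j>0\), \(L_1=\{z=0\}\) has the largest weight and \(L_j=\{w=c_jz\}\) for \(j\geq 2\). If the origin is not klt, then one of the following holds near it.
\begin{enumerate}
\item[(i)] \(\mu_1<1\) and \(\sum_j\mu_j=2\). Then \(\omega\) is asymptotic to the complex hyperbolic cone metric \(-3\,\dd\log(-\log\|\cdot\|^2)\). Here \(\|\cdot\|\) is a metric on \(\mathcal O(-1)\) for which \(3\,\dd\log\|\cdot\|^2\) is the flat metric on \(\mathbf{CP}^1\) of area \(6\pi\) and angles \(2\pi(1-\mu_j)\).
\item[(ii)] \(\mu_1=1\) and \(\sum_{j\ge2}\mu_j<1\). Then Theorem \ref{thm:main}(a) holds with \(k=0\) and the branches \(L_2,\dots,L_d\).
\item[(iii)] \(\mu_1=1\) and \(\sum_{j\ge2}\mu_j=1\). Where \(\xi=w/z\) is bounded, \(\omega\) is asymptotic to
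\[\frac4{t^2}\Bigl(\Bigl|\frac{dz}z\Bigr|^2+\prod_{j\ge2}|\xi-c_j|^{-2\mu_j}|d\xi|^2\Bigr).\]
Where \(\xi\) is large, it is asymptotic to the product of the Poincar\'e metrics in the variables \(w\) and \(z^2/w\), each multiplied by a unit on the blow-up.
\end{enumerate}
\end{corollary}

\subsection*{Outline}
Section \ref{sec:curves} collects the data on the curve \(D\). In Section \ref{sec:approx} we assemble them into a Hermitian metric \(g\) and a volume form. The metric \(g\) need not be K\"ahler, and we only bound its curvature from above. The errors caused by the collisions are dominated by the complex Hessian of a function that tends to zero. The use of such an auxiliary function comes from Guenancia and P\u aun \cite{GP}.

Section \ref{sec:apriori} uses standard methods to bound \(\tr_\omega g\) by a power of \(1/|z|\). In Section \ref{sec:conv} we prove that the ratio of the volume forms tends to one. We then apply the Chern-Lu inequality with a large multiple of the potential, in the spirit of \cite{TWY}. The multiple is chosen in terms of the supremum of \(\log\tr_\omega g\) one step further along the end. This gives a recursion that improves the crude bound to the sharp one, with no linear theory. Section \ref{sec:general} returns to lines.

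\section{Cone metrics on the boundary curves}\label{sec:curves}

Write \(e_E=-E\cdot E\). For a node \(p\in E\cap E'\), write \(b_p=\sqrt{1+4\lambda_E\lambda_{E'}}\).

\begin{lemma}\label{lem:lambda}
The system \eqref{eq:lambda} has a unique positive solution.
\end{lemma}

\begin{proof}
We seek a fixed point of the order preserving map
\[T(\lambda)_E=(2e_E)^{-1}\sum_p\sqrt{1+4\lambda_E\lambda_{E'}} .\]
The contracted curves have negative definite intersection matrix. Hence there are \(x_E>0\), for \(E\) of type \(2\), with \(e_Ex_E>\sum_px_{E'}\), where \(x_{E'}=0\) in type \(0\). For large \(K\),
\[T(Kx^2)_E\le(2e_E)^{-1}\sum_p(1+2Kx_Ex_{E'})\le Kx_E^2 .\]
Since \(T(0)>0\), the iterates \(T^n(0)\) increase to a positive fixed point. If \(\lambda,\tilde\lambda\) are two fixed points and \(s=\max_E\lambda_E/\tilde\lambda_E>1\), then \(\lambda\le T(s\tilde\lambda)<s\tilde\lambda\) in every entry. This contradicts the choice of \(s\).
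\end{proof}

Let \(E^\circ\) be \(E\) minus its nodes. Call a point of \(E^\circ\) \emph{special} if \(m>1\) or \(\mu>0\), and put \(\nu=1-\mu\) there. Adjunction gives
\[(K_Y+D+B)|_E=K_E+\sum_{\text{nodes}}p+\sum_{\text{special}}(1-\nu/m)\,p .\]
This divisor has positive degree in type \(0\) and degree zero otherwise. So \(\sigma_E\) exists and is unique; see \cite{He} for the hyperbolic case, in which \(\Ric(\sigma_E)=-\sigma_E\). A curve of type \(2\) is rational.

In the chart at a special point there is a coordinate \(W=W(w)\) on \(E\) such that \(\sigma_E\) equals \(-2\,\dd\log(1-|W|^{2\nu})\) in type \(0\), and \(\dd|W|^{2\nu}\) in types \(1\) and \(2\). In particular \(u(w)-u(0)=O(|w|^\nu)\), and the same bound holds for its derivatives with respect to \(\log w\).

A Hermitian metric on the normal orbibundle of \(E^\circ\) is given in each chart by a function \(\psi(w)\), such that
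\[t_E:=t+\psi(w)\]
is minus the logarithm of the squared norm.

\begin{lemma}\label{lem:data}
We can choose these Hermitian metrics, a continuous function \(q\) on each \(E^\circ\) of type \(2\), and the charts at the nodes and special points, so that the following hold.
\begin{enumerate}
\item In type \(0\), \(\psi\) is smooth. In type \(1\), \(3\,\dd\psi=-\sigma_E\). In type \(2\), \(\psi\) is harmonic and \(2\,\dd q=\sigma_E\).
\item At a special point, \(\psi=0\) in types \(0\) and \(2\), and \(\psi=-|W|^{2\nu}/3\) in type \(1\).
\item At a node \(p\), if \(E=\{z=0\}\) has type \(0\) then
\[\sigma_E=\frac{2}{t'^2}\Bigl|\frac{dw}w\Bigr|^2,\qquad\psi=\lambda_{E'}t' .\]
If it has type \(2\) then, for constants \(c_0,c_1\) and a holomorphic function \(f\),
\[\sigma_E=\frac1{\lambda_E^2}\Bigl|\frac{dw}w\Bigr|^2,\qquad\psi=\frac{b_pt'}{2\lambda_E}+c_0,\qquad q=\frac{t'^2}{4\lambda_E^2}+c_1t'+\operatorname{Re}f(w).\]
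The symmetric statements hold for \(E'\) in the same chart.
\end{enumerate}
\end{lemma}

\begin{proof}
At each node, replace \(w\) by a function of \(w\) and \(z\) by a function of \(z\) to put \(\sigma_E\) and \(\sigma_{E'}\) in the stated form. In type \(0\), define \(\psi\) by a partition of unity.

In the other types we solve a Poisson equation on \(E\). The only obstruction is that the current \(\dd\psi\) must have total mass \(-2\pi e_E\). In type \(1\) this is the normalization of the area. In type \(2\) the prescribed poles have mass \(-2\pi\sum_pb_p/(2\lambda_E)\), so the condition is \eqref{eq:lambda}.

The solutions have the required local form up to harmonic functions. We remove these by substitutions \(z\mapsto ze^{f_1(w)}\), where \(f_1\) is \(\mathbf Z_m\)-invariant at a special point. At a node we also substitute \(w\mapsto we^{f_2(z)}\), and we take \(f_1(0)=f_2(0)=0\). This leaves the coordinates on \(E\) and \(E'\) unchanged.

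Finally, let \(q_1\) be a smooth function on \(E^\circ\) equal to \(t'^2/(4\lambda_E^2)\) near each node. The form \(\sigma_E/2-\dd q_1\) has compact support in \(E^\circ\subset\C\), and its density is in \(L^{s}\) for some \(s>1\). Adding its logarithmic potential to \(q_1\) gives \(q\).
\end{proof}

At a special point, \(q\) is \(|W|^{2\nu}/2\) plus a harmonic function. Hence, on compact subsets of \(E^\circ\),
\begin{equation}\label{eq:grad}
|\p\psi|^2\le C\sigma_E,\qquad |\p q|^2\le C\sigma_E .
\end{equation}

\section{The approximate solution}\label{sec:approx}

We identify Hermitian metrics with their \((1,1)\)-forms. We say that \(g\) has \emph{curvature at most} \(\Theta\), a real \((1,1)\)-form, if its Chern curvature satisfies \(R(\xi,\bar\xi,\zeta,\bar\zeta)\le\Theta(\xi,\bar\xi)|\zeta|_g^2\). Equivalently, \(\dd\log|\zeta|_g^2\ge-\Theta\) for every local holomorphic vector field \(\zeta\) without zeros. We use two elementary facts.
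\begin{enumerate}
\item[(A)] If \(g=\sum e^{f_i}|\eta_i|^2\), with \(\eta_i\) holomorphic and \(\dd f_i\ge-\Theta\), then \(g\) has curvature at most \(\Theta\).
\item[(B)] Fix coordinates \(\zeta_1,\zeta_2\) and a holomorphic coframe. Suppose that the matrix of \(g\), its inverse and its first two derivatives are bounded by powers of \(t\). Then a perturbation of the matrix that is \(O(|z|^c)\) in \(C^2\) raises the curvature bound by at most \(|z|^{c/2}(|d\zeta_1|^2+|d\zeta_2|^2)\), for small \(|z|\).
\end{enumerate}
The first follows from the convexity of \(\log\sum e^{x_i}\). The second holds because the curvature is a polynomial in the quantities listed.

Let \(\Sigma\) be the union of \(\supp B\) and the curves \(\{w=0\}\) in the special charts. The aim of this section is the next proposition.

\begin{proposition}\label{prop:approx}
On a punctured neighbourhood of \(D\) there is a smooth function \(\tau=e^\rho\), comparable to \(t+t'\) in the node charts and to \(t\) in the others. There are also a volume form \(dV_0\) and a function \(\Psi\), both smooth off \(\Sigma\), and a \((1,1)\)-form \(S\ge0\), with the following property. Put \(\omega_0=\dd\log dV_0\). For every \(\alpha\in(0,1/2]\) there is a Hermitian metric \(g\), smooth off \(\Sigma\), such that off \(\Sigma\) and for large \(\tau\):
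\begin{enumerate}
\item \(\omega_0+\dd\Psi\ge(1-C\tau^{-\alpha})g+S\) and \(\omega_0-\dd\Psi\le(1+C\tau^{-\alpha})g\);
\item \(g^2=(1+O(\tau^{-\alpha}))\,dV_0\);
\item \(g\) has curvature at most \(C\tau^\alpha g+S\);
\item \(|\p\rho|^2\le Cg\), \(\pm\dd\rho\le Cg\) and \(0\le\Psi\le\tau^{-1}\);
\item \(g\) agrees with the models in Theorem \ref{thm:main} up to a factor \(1+O(\tau^{-\alpha})\).
\end{enumerate}
\end{proposition}

Take disjoint charts at the nodes and special points as in Lemma \ref{lem:data}. Cover the rest of \(D\) by finitely many \emph{ordinary} charts that stay away from these points. In type \(2\) we arrange that \(\psi=0\) in the ordinary charts too. We define \(g\), \(dV_0\) and \(\tau\) in each chart and then patch. Both \(\Psi\) and \(S\) will vanish outside the special charts. Fix a smooth function \(0\le\chi\le1\) with \(\chi=0\) on \((-\infty,1]\) and \(\chi=1\) on \([2,\infty)\).

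\subsection{The ansatz}
In a chart along a component \(E\) of type \(k\), we regard \(\sigma_E,\psi,q\) as independent of \(z\) and put
\begin{equation}\label{eq:ansatz}
g^\circ=(k+2)\frac{|\p t_E|^2}{t_E^2}+\frac{\sigma_E}{t_E^k},\qquad dV^\circ=\frac{2(k+2)}{\Lambda}\Bigl|\frac{dz}z\Bigr|^2\wedge\sigma_E .
\end{equation}
Here \(\Lambda=t_E^{k+2}\) for \(k=0,1\), and \(\Lambda=(t_E^2-q)^2\) for \(k=2\).

\begin{lemma}\label{lem:ansatz}
In the ordinary and special charts, away from \(\Sigma\), the metric \(g^\circ\) has curvature at most \(Cg^\circ\). The function \(\log t_E\) has bounded gradient and complex Hessian with respect to \(g^\circ\). Moreover,
\begin{gather}
\dd\log dV^\circ=(1+O(t^{-1}))\,g^\circ,\qquad (g^\circ)^2=(1+O(t^{-1}))\,dV^\circ,\label{eq:ans1}\\
g^\circ=(1+O(t^{-1/2}))\bigl((k+2)t^{-2}|dz/z|^2+t^{-k}\sigma_E\bigr).\label{eq:ans2}
\end{gather}
\end{lemma}

\begin{proof}
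The statements about \(\log t_E\) and \((g^\circ)^2\), and \eqref{eq:ans2}, follow directly from Lemma \ref{lem:data} and \eqref{eq:grad}. We check the other two in each type.

If \(k=0\), then \(\dd\log dV^\circ=g^\circ-2t_E^{-1}\dd\psi\). In a special chart the curvature is nonpositive by (A). In an ordinary chart, near \(t=T\), the metric is uniformly positive and uniformly smooth in the coordinates \((T^{-1}\log z,w)\). So its curvature is bounded.

If \(k=1\), then \(\dd\log dV^\circ=-3\,\dd\log t_E=g^\circ\). Locally \(\sigma_E=|d\xi|^2\), and \(t_E=t-|\xi|^2/3\) after multiplying \(z\) by a unit. Thus \(g^\circ\) is complex hyperbolic.

If \(k=2\), then \(t_E=t\) and the curvature is nonpositive by (A). Furthermore,
\[\dd\log dV^\circ=4t^{-2}|\p t|^2-2\,\dd\log(1-q/t^2).\]
The last term contributes \(2t^{-2}\dd q=t^{-2}\sigma_E\), up to an error \(O(t^{-1})g^\circ\), by \eqref{eq:grad}.
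\end{proof}

In an ordinary chart we take \(g=g^\circ\), \(dV_0=dV^\circ\) and \(\tau=t_E\). Items (1)--(5) hold there by the lemma.

\subsection{Nodes}
The quadratic form \(Q\) has discriminant \(b_p^2-4\lambda_E\lambda_{E'}=1\). So \(Q=\ell_1\ell_2\), where \(\ell_1,\ell_2\) are linear in \((t,t')\), with nonnegative coefficients and determinant \(\pm1\). It follows that
\[g_Q:=-2\,\dd\log Q=2\frac{|\p\ell_1|^2}{\ell_1^2}+2\frac{|\p\ell_2|^2}{\ell_2^2},\qquad dV_Q:=g_Q^2=\frac8{Q^2}\Bigl|\frac{dz}z\Bigr|^2\wedge\Bigl|\frac{dw}w\Bigr|^2 .\]
In particular \(\dd\log dV_Q=g_Q\), and \(g_Q\) has nonpositive curvature.

We describe the construction on the half \(1\le t'\le t\) of the chart, which is adjacent to \(E\). For \(t'\ge t/2\) it produces \(g_Q\), \(dV_Q\) and \(t+t'\), so it matches the symmetric construction on the other half. Put
\[\tau=t_E+\chi(4t'/t)(t+t'-t_E).\]

If \(E\) has type \(0\), then \(Q=t't_E\). Hence \(g^\circ=g_Q\) and \(dV^\circ=dV_Q\), and we take these as \(g\) and \(dV_0\). Only (4) needs checking. Where \(t'\le t/4\), \(\tau\) is a linear factor of \(Q\), so (4) holds. Where \(t'\ge t/4\), it holds because
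\begin{equation}\label{eq:flatnode}
g_Q\ \text{ is uniformly equivalent to }\ t^{-2}\bigl(|dz/z|^2+|dw/w|^2\bigr).
\end{equation}

Suppose that \(E\) has type \(2\). Then \(Q=\lambda_E\ell_+\ell_-\), with \(\ell_\pm=t+(b_p\pm1)t'/(2\lambda_E)\). Now \eqref{eq:flatnode} holds on the whole half, and it gives (4). Define
\[g=2\frac{|\p\ell_+|^2}{m_+^2}+2\frac{|\p\ell_-|^2}{m_-^2},\qquad m_\pm=t_E+\chi(t'/t^{1-\alpha})(\ell_\pm-t_E).\]
Since \(\ell_\pm-t_E=\pm t'/(2\lambda_E)-c_0\), we have \(g=g^\circ\) for \(t'\le t^{1-\alpha}\) and \(g=g_Q\) for \(t'\ge2t^{1-\alpha}\). Everywhere \(m_\pm=(1+O(t^{-\alpha}))\ell_\pm\), which gives (5). As functions of \((t,t')\), the \(m_\pm\) have bounded first derivatives, and their second derivatives are \(O(t^{\alpha-1})\). So \(\dd\log m_\pm\le Ct^\alpha g\), and (A) gives (3).

By Lemma \ref{lem:data}, \(\lambda_E(t_E^2-q)=Q+Q_1\), where \(Q_1\) is an affine function of \((t,t')\) plus the real part of a holomorphic function of \(w\). Let
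\[v_1=\log(dV^\circ/dV_Q)=-2\log(1+Q_1/Q).\]
In the coordinates \((\log z,\log w)\), the function \(Q_1\) is pluriharmonic with bounded gradient. Therefore \(v_1=O(t^{-1})\), \(\p v_1=O(t^{-2})\) and \(\dd v_1=O(t^{-3})\) in these coordinates. Set
\[dV_0=\exp\bigl((1-\chi(4t'/t))\,v_1\bigr)\,dV_Q .\]
Then \(dV_0=(1+O(t^{-1}))dV_Q\) and \(\omega_0=(1+O(t^{-1}))g_Q\), which give (1) and (2).

\subsection{Colliding branches}
In a special chart write
\[w_j=w-a_j(z),\qquad P=\prod_j|w_j|^{-2\mu_j}.\]
Since the \(a_j\) are distinct Puiseux series, there are \(0<\kappa<1<N\) such that, for small \(z\) and \(j\ne l\),
\begin{equation}\label{eq:puiseux}
|z|^N\le|a_j-a_l|\le|z|^{2\kappa},\qquad|z(a_j-a_l)'|\le C|a_j-a_l| .
\end{equation}
Let \(\chi_j\) be the partition of unity obtained by normalizing the functions
\[\prod_{l\ne j}\bigl(1-\chi(|w_j|/|w_l|)\bigr).\]
One of these functions equals \(1\) at each point, and \(|w_j|\le2\min_l|w_l|\) on \(\supp\chi_j\). With \(\vartheta=\chi(|w|/|z|^\kappa)\), define
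\begin{gather*}
g_j=(k+2)t^{-2}|dz/z|^2+e^{u(0)}t^{-k}P\,|dw_j|^2,\\
g=\vartheta g^\circ+(1-\vartheta)\sum_j\chi_jg_j,\qquad dV_0=|w|^{2\mu}P\,dV^\circ,\qquad\tau=t+\vartheta\psi .
\end{gather*}
The monodromy and the group \(\mathbf Z_m\) permute the branches, so \(g\), \(dV_0\) and \(\tau\) are well defined on \(Y\). Off \(\Sigma\) we have \(\omega_0=\dd\log dV^\circ\), and each \(g_j\) has nonpositive curvature by (A).

Where \(|w|\ge2|z|^\kappa\) we have \(g=g^\circ\), \(|w|^{2\mu}P=1+O(|z|^\kappa)\) and \(P^{1/2}|za_j'|=O(|z|^\kappa)\). So this region is covered by Lemma \ref{lem:ansatz}. For the rest, fix \(\varepsilon>0\) with
\begin{equation}\label{eq:eps}
3\varepsilon<\min\{\kappa\nu/2-2N\varepsilon,\ 2\kappa(\nu-\varepsilon)\},
\end{equation}
and put
\[G=|dz/z|^2+\sum_j|w_j|^{2\varepsilon}|dw_j/w_j|^2 .\]
Let \(S=|z|^{3\varepsilon}G\) on \(\{|w|\le2|z|^\kappa\}\), and \(S=0\) elsewhere.

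\begin{lemma}\label{lem:collision}
Let \(x\notin\Sigma\) be a point with \(|w|\le2|z|^\kappa\) and \(|z|\) small, and let \(j\) minimize \(|w_j(x)|\). At \(x\), the metric \(g\) has curvature at most \(S\), and
\[g=(1+O(|z|^{\kappa\nu/2}))\,g_j,\qquad\pm(\omega_0-g)\le Ct^{-1/2}g+S .\]
\end{lemma}

\begin{proof}
Let \(r=|w_j(x)|\). The first two claims are clear if \(g=g_j\) near \(x\). Otherwise, either \(|w|\ge|z|^\kappa\), or \(x\in\supp\chi_l\) for some \(l\ne j\). For any such \(l\) we have \(|a_j-a_l|\le3r\). So in both cases \(r\ge|z|^N/3\).

Use the coordinates \(\zeta_1=\log z\) and \(\zeta_2=w_j/r\) on a polydisc of small fixed radius about \(x\). For every \(l\) we have \(w_l=w_j+(a_j-a_l)\), and at \(x\) both terms have modulus at most \(2|w_l|\). By \eqref{eq:puiseux}, the functions \(\log(w_l/w_l(x))\) are bounded and holomorphic on the polydisc. Hence \(\log P\), \(\vartheta\) and all the \(\chi_l\) have bounded derivatives there. In the holomorphic coframe
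\[\eta_1=dz/z,\qquad\eta_2=P(x)^{1/2}dw_j,\]
the metric \(g_j\) satisfies the hypothesis of (B).

If \(x\in\supp\chi_l\), then
\[P(x)^{1/2}dw_l=\eta_2+P(x)^{1/2}z(a_j-a_l)'\,\eta_1 .\]
The last coefficient is holomorphic, and its modulus is at most
\[Cr^{-\mu}|a_j-a_l|\le C|a_j-a_l|^\nu\le C|z|^{2\kappa\nu}.\]
So the matrix of \(g_l-g_j\) is \(O(|z|^{\kappa\nu})\) in \(C^2\). If \(|w|\ge|z|^\kappa\), this applies to all \(l\), including \(l=0\). In that case the matrix of \(g^\circ-g_0\) is also \(O(|z|^{\kappa\nu})\) in \(C^2\). Indeed, with derivatives,
\[|w|^{2\mu}P=1+O(|z|^\kappa),\quad u-u(0)=O(|w|^\nu),\quad\psi=O(|w|^{2\nu}),\]
and the coefficients of \(\p\psi\) in our coframe are \(O(|w|^\nu)\).

It follows that \(g-g_j=O(|z|^{\kappa\nu})\) in \(C^2\) at \(x\), which gives the comparison with \(g_j\). By (B), the curvature is at most
\[|z|^{\kappa\nu/2}\bigl(|dz/z|^2+|dw_j/w_j|^2\bigr)\le C|z|^{\kappa\nu/2-2N\varepsilon}G\le S .\]

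For the last claim we use \eqref{eq:ans1} and \eqref{eq:ans2}. Up to factors \(1+O(t^{-1/2})\), each of \(\omega_0\) and \(g\) is the sum of \((k+2)t^{-2}|dz/z|^2\) and a second nonnegative term. These second terms are at most \(C|w|^{2\nu}|dw/w|^2\) and \(C|w_j|^{2\nu}|dw_j/w_j|^2\) respectively. Both are bounded by \(C|z|^{2\kappa(\nu-\varepsilon)}G\), which is \(o(1)S\) by \eqref{eq:eps}.
\end{proof}

The lemma gives (2), (3) and (5). The bounds on \(\rho\) in (4) are clear, except when \(k=1\) and \(|z|^\kappa\le|w|\le2|z|^\kappa\). There they hold because \(|\p(\vartheta\psi)|^2\) and \(\pm\dd(\vartheta\psi)\) are at most
\[C|w|^{2\nu}\bigl(|dz/z|^2+|dw/w|^2\bigr)\le Ctg .\]

To obtain (1), take a radial cut-off \(\tilde\chi(w)\), supported in the chart and equal to \(1\) near \(w=0\), and set
\[\Psi=\tilde\chi(w)\,|z|^{2\varepsilon}\Bigl(1+\sum_j|w_j|^{2\varepsilon}\Bigr).\]
Near \(w=0\),
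\[\dd\Psi=\varepsilon^2|z|^{2\varepsilon}\Bigl(\Bigl|\frac{dz}z\Bigr|^2+\sum_j|w_j|^{2\varepsilon}\Bigl|\frac{dz}z+\frac{dw_j}{w_j}\Bigr|^2\Bigr)\ge c|z|^{2\varepsilon}G\ge2S .\]
Away from \(w=0\), \(\dd\Psi=O(|z|^{2\varepsilon})\) in the coordinates \((\log z,w)\). So \(\dd\Psi\ge2S-t^{-1}g\) everywhere. Together with Lemmas \ref{lem:ansatz} and \ref{lem:collision}, this proves (1).

\begin{proof}[Proof of Proposition \ref{prop:approx}]
The overlaps of the charts stay away from the nodes and special points. For large \(t\), the local objects there are \(g^\circ\), \(dV^\circ\) and \(t_E\), up to the smooth factor \(|w|^{2\mu}P=1+O(|z|)\). The data on \(E\) are intrinsic. Hence the local versions of \(g\), \(\log dV_0\) and \(\tau\) differ by \(O(|z|)\), with all derivatives in \((\log z,w)\). We patch them with a smooth orbifold partition of unity. By (B), and because \(|z|\) is smaller than any power of \(1/t\), the properties (1)--(5) persist. Near any point of \(D\) that is neither a node nor special, \(g\) equals \(g^\circ\) up to such errors for large \(t\). So (5) holds at these points too, by \eqref{eq:ans2}.
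\end{proof}

\section{A priori estimate}\label{sec:apriori}

We use the maximum principle in the following form, which goes back to Jeffres \cite{Je}.

\begin{lemma}\label{lem:max}
Let \(K\) be a compact subset of a complex surface with a smooth Hermitian metric \(\gamma\), and let \(\Sigma\) be a closed complex curve in the surface. Let \(H\) be smooth off \(\Sigma\) and bounded above on \(K\setminus\Sigma\). Then either \(\sup_KH=\sup_{\p K}H\), or there are points \(x_i\in K\setminus\Sigma\) with \(H(x_i)\to\sup_KH\) and \(\dd H(x_i)\le o(1)\gamma\).
\end{lemma}

\begin{proof}
Take the maximum points of \(H+\delta\log\|s_\Sigma\|^2\), for a smooth metric on \(\mathcal O(\Sigma)\), and let \(\delta\to0\).
\end{proof}

We refer to the \(x_i\) as \emph{almost maximum points}. We also need the Chern-Lu inequality. If \(\omega\) is K\"ahler with \(\Ric(\omega)\ge-\omega-\Xi\), where \(\Xi\ge0\), and if the Hermitian metric \(g\) has curvature at most \(\Theta\), then
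\begin{equation}\label{eq:CL}
\Delta_\omega\log\tr_\omega g\ge-1-\tr_\omega(\Xi+\Theta),\qquad\Delta_\omega:=\tr_\omega\dd .
\end{equation}

Take a log resolution \(Z\to Y\) that is an isomorphism wherever \(Y\) and \(\supp(D+B)\) are smooth, and on which the strict transforms \(B_i\) of the components of \(B\) are disjoint. Let \(F\) run over the exceptional curves and the strict transforms of the components of \(D\). The pull-back of \(K_X+\Delta\) is
\[K_Z+\sum\mu_iB_i+\sum c_FF,\qquad c_F\le1 .\]
Let \(Z^\circ\) be the complement of all the \(B_i\) and \(F\). Let \(\theta\ge0\) be a smooth form in this class, pulled back from \(X\).

The class becomes ample after subtracting a suitable combination \(\sum n_FF\) with all \(n_F>0\). So we can choose metrics for the defining sections, with \(|s_i|,|s_F|<1/e\), such that the function
\[h=\sum n_F\log|s_F|^2\]
satisfies \(\theta+\dd h=\omega_Z\) on \(Z^\circ\), for a K\"ahler metric \(\omega_Z\) on \(Z\). Choose a smooth volume form \(dV_Z\) so that
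\[dV=dV_Z\prod|s_i|^{-2\mu_i}\prod|s_F|^{-2c_F}\]
satisfies \(\dd\log dV=\theta\) on \(Z^\circ\). By \cite[Theorem C]{BG}, \(\omega=\theta+\dd v\) for a \(\theta\)-plurisubharmonic function \(v\) that is smooth on \(Z^\circ\), with
\[\omega^2=e^v\,dV\ \text{ on } Z^\circ,\qquad\int_{Z^\circ}\omega^2=\int_Z\theta^2 .\]

For small \(c>0\), put
\[\psi_c=c\sum|s_i|^{2-2\mu_i},\qquad\psi_P=\psi_c-c\sum\log(-\log|s_F|^2).\]
Then \(\omega_c=\omega_Z+\dd\psi_c\) is the standard cone metric along the smooth divisor \(\bigcup B_i\). Its bisectional curvature is bounded above, by the appendix of Li and Rubinstein to \cite{JMR}. The form \(\omega_P=\omega_Z+\dd\psi_P\) is the standard metric with the same cones and with cusps along the \(F\), see \cite{G}. It satisfies
\[\omega_P^2\ge C^{-1}dV_Z\prod|s_i|^{-2\mu_i}\prod|s_F|^{-2}(\log|s_F|^2)^{-2}.\]

\begin{proposition}\label{prop:apriori}
On \(Z^\circ\) we have \(\delta h-C_\delta\le v\le C\) for every \(\delta>0\), and \(\tr_\omega\omega_c\le Ce^{-Ch}\).
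\end{proposition}

The bound on \(v\) is known \cite{So,DGG}, and the second bound is an instance of the methods of \cite{Ts,Pa,GW}. We give the proof because we need uniformity along the \(B_i\).

\begin{proof}
For \(0<\epsilon<1\), let \(dV_\epsilon\) be obtained from \(dV\) by replacing each \(|s_F|^2\) with \(|s_F|^2+\epsilon\). The equation
\[\omega_\epsilon^2=e^{v_\epsilon}dV_\epsilon,\qquad\omega_\epsilon=\theta+\epsilon\omega_Z+\dd v_\epsilon,\]
has a bounded solution \cite{EGZ}. By \cite[Theorem A]{GP}, \(\omega_\epsilon\) is a K\"ahler metric off \(\bigcup B_i\) that is quasi-isometric to \(\omega_c\). The constants below do not depend on \(\epsilon\).

The integrals \(\int e^{v_\epsilon}dV_\epsilon\) are bounded. Jensen's inequality on a fixed ball, together with the compactness of normalized quasi-plurisubharmonic functions, gives \(v_\epsilon\le C\).

For \(0<\delta\le1\), the function \(\delta(h+\psi_P)-v_\epsilon\) tends to \(-\infty\) along \(\bigcup F\). At its almost maximum points \(\omega_\epsilon\ge\delta\omega_P\). Since \(c_F\le1\), at these points
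\[e^{v_\epsilon}\ge C^{-1}\delta^2\prod(\log|s_F|^2)^{-2}.\]
As \(\delta h+2\sum\log(-\log|s_F|^2)\) is bounded above, the supremum of our function is at most \(C_\delta\). Hence \(v_\epsilon\ge2\delta h-C_\delta\).

Next let \(y=\sum_{c_F<0}|c_F|\log(|s_F|^2+\epsilon)\). Since \(\dd\log(|s_F|^2+\epsilon)\ge-C\omega_Z\), we have \(\Ric(\omega_\epsilon)\ge-\omega_\epsilon-\Xi\) with \(\Xi=C\omega_Z+\dd y\ge0\). By \eqref{eq:CL}, for a large constant \(A\) the function
\[H=\log\tr_{\omega_\epsilon}\omega_c+y+A(h+\psi_c-v_\epsilon)\]
satisfies \(\Delta_{\omega_\epsilon}H\ge\tr_{\omega_\epsilon}\omega_c-C\). It is bounded above and tends to \(-\infty\) along \(\bigcup F\). At its almost maximum points the trace is bounded. Since \(v_\epsilon\ge h-C\), we get \(H\le C\), and so \(\tr_{\omega_\epsilon}\omega_c\le Ce^{-Ch}\).

By the equation and the usual higher order estimates, a subsequence of the \(v_\epsilon\) converges smoothly on compact subsets of \(Z^\circ\). The limit \(v_\infty\) solves the same equation as \(v\) there, and it satisfies the required bounds. It remains to show that \(v_\infty=v\).

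Let \(h'=h+c\sum\log|s_i|^2\), which is \(\theta\)-plurisubharmonic for small \(c>0\). The function \((1-\delta)v+\delta h'-v_\infty\) tends to \(-\infty\) at the boundary of \(Z^\circ\). At its maximum \(\theta+\dd v_\infty\ge(1-\delta)\omega\), and therefore \(v\le v_\infty-2\log(1-\delta)\). For small \(\delta\), the maximum value is then at most \(\delta(h'-v_\infty)+C\delta\le C\delta\). Letting \(\delta\to0\) gives \(v\le v_\infty\). By Fatou's lemma,
\[\int e^{v_\infty}dV\le\int\theta^2=\int e^vdV,\]
and so \(v=v_\infty\).
\end{proof}

Now let \(U=\{\rho\ge\rho_0\}\subset Y\setminus D\), with \(\rho_0\) so large that \(Z\to Y\) is an isomorphism over \(U\). The \emph{shells} \(\{R_1\le\rho\le R_2\}\) in \(U\) are compact. On each of them \(g\) dominates a smooth metric, so we may replace \(\gamma\) by \(g\) in Lemma \ref{lem:max}. On \(U\setminus\Sigma\) put
\[\varphi=\log(\omega^2/dV_0),\qquad\text{so that}\quad\omega=\omega_0+\dd\varphi .\]

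\begin{corollary}\label{cor:apriori}
The function \(\varphi\) is bounded on each shell, and \(\log\tr_\omega g\le C\tau\). There is a function \(\hat h\le C\) with \(\omega_0+\dd\hat h\ge0\) such that, for every \(\delta>0\), \(\varphi-\delta\hat h\to+\infty\) as \(\tau\to\infty\).
\end{corollary}

\begin{proof}
The form \(dV\) corresponds to a smooth metric on \(K_X+\Delta\). So in our charts it is comparable to \(P|dz/z|^2\wedge|dw|^2\), or to \(|dz/z|^2\wedge|dw/w|^2\) at a node. Hence \(\Phi=\log(dV_0/dV)\) satisfies \(|\Phi|\le C\log\tau\). On the other hand, \(-h\) is comparable to \(\tau\). Since \(\varphi=v-\Phi\), the claims about \(\varphi\) follow with \(\hat h=h-\Phi\).

It remains to see that \(g\le e^{C\tau}\omega_c\). Consider a special chart, the other charts being simpler. Each of \(z\), \(w\) and the local equations \(f_i=\prod_{l}w_l\) of the components of \(B\) becomes a holomorphic function on \(Y\) after multiplication by a power of \(z\). On \(Z\), the function so obtained from \(f_i\) is locally a unit times \(s_i\) times a monomial in the \(s_F\). Therefore
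\[|dz|^2+|dw|^2+\sum_i|f_i|^{-2\mu_i}|df_i|^2\le e^{C\tau}\omega_c .\]
On \(\supp\chi_j\) we have \(|w_l|\ge|z|^N/3\) for all \(l\ne j\), and on \(\supp\vartheta\) we have \(|w|\ge|z|^\kappa\). So \(g\) is at most \(e^{C\tau}\) times the left hand side.
\end{proof}

\section{Convergence to the approximate solution}\label{sec:conv}

In this section, (1)--(5) refer to Proposition \ref{prop:approx}. Recall that \(\varphi\), \(\Psi\) and \(\tau\) do not depend on the parameter \(\alpha\).

\subsection{Volume forms}

\begin{proposition}\label{prop:C0}
There is \(\alpha_0\in(0,1/2]\) such that \(|\varphi|\le C\tau^{-\alpha_0}\).
\end{proposition}

\begin{proof}
We use the metric \(g\) with \(\alpha=1/2\), and we take \(\rho_0\) large.

\emph{Upper bound.} On \(\{\rho_0\le\rho<R\}\) let \(\beta=-4\log(1-e^{\rho-R})\). By (4), \(\dd\beta\le Ce^{\beta/2}g\). The function \(H=\varphi+\Psi-\beta\) tends to \(-\infty\) as \(\rho\to R\). At its almost maximum points, (1) gives
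\[\omega\le\omega_0-\dd\Psi+\dd\beta+o(1)g\le Ce^{\beta/2}g ,\]
and then \(\varphi\le\beta+C\) by (2). Taking into account the boundary \(\{\rho=\rho_0\}\), we get \(H\le C\) independently of \(R\). Letting \(R\to\infty\) gives \(\varphi\le C\).

\emph{Lower bound.} For \(0<\delta<1/2\), the function \(H=-\varphi+(1-\delta)\Psi+\delta\hat h\) tends to \(-\infty\) as \(\tau\to\infty\). At its almost maximum points,
\[\omega\ge(1-\delta)(\omega_0+\dd\Psi)-o(1)g\ge g/4 ,\]
and so \(\varphi\ge-C\) there. Thus \(H\le C\) independently of \(\delta\). Letting \(\delta\to0\) gives \(\varphi\ge-C\).

\emph{Decay.} Fix \(M\ge1\) with \(|\varphi|+\Psi\le M\). For \(\rho_1\ge\rho_0\) and \(0<\alpha_0\le1/2\), now let
\[\beta=Me^{-\alpha_0(\rho-\rho_1)}\quad\text{on }\{\rho\ge\rho_1\}.\]
Then \(\pm\dd\beta\le C\alpha_0\beta g\) and \(\tau^{-1/2}\le e^{-\rho_1/2}\beta\). Put \(b=\beta/(20M)\le1/20\). We choose \(\alpha_0\) small and \(\rho_1\) large, so that \(\Psi\le b\), \(|\log(g^2/dV_0)|\le b\) and
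\[\omega_0-\dd(\Psi-\beta)\le(1+b)g,\qquad\omega_0+\dd(\Psi-\beta)\ge(1-b)g .\]
For small \(\delta>0\), the functions
\[H_\pm=\pm\varphi+\Psi-\beta-\delta(\rho-\rho_1)\]
are nonpositive on \(\{\rho=\rho_1\}\) and tend to \(-\infty\) along the end. At the almost maximum points of \(H_+\) we have \(\omega\le(1+b+C\delta)g\). At those of \(H_-\) we have \(\omega\ge(1-b-C\delta)g\). In either case \(\pm\varphi\le5b+C\delta\) at these points, and so \(H_\pm\le6b-\beta+C\delta\le C\delta\) there. Hence \(\sup H_\pm\le C\delta\). Letting \(\delta\to0\) gives \(|\varphi|\le\beta\).
\end{proof}

\subsection{Metrics}
From now on, \(g\) is the metric of Proposition \ref{prop:approx} with \(\alpha=\alpha_0/3\). We increase \(\rho_0\) accordingly.

\begin{proposition}\label{prop:C2}
We have \(\tr_\omega g\le2+C\tau^{-\alpha}\).
\end{proposition}

\begin{proof}
Put \(f=\log\tr_\omega g\) and
\[M(R)=\max\Bigl\{1,\sup_{\rho_0\le\rho\le R}f\Bigr\}.\]
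By Corollary \ref{cor:apriori}, \(M(R)\le Ce^R\). Fix a large \(R\) and write \(T=e^R\). On the shell \(K=\{|\rho-R|\le1\}\) consider
\[H=f-A\bigl(\varphi-\Psi+T^{-\alpha}(\rho-R)^2\bigr),\qquad A=T^{2\alpha}+T^\alpha M(R+1).\]
Let \(\delta=\sup_K|\varphi-\Psi|\). By Proposition \ref{prop:C0}, \(\delta\le CT^{-3\alpha}\).

From \eqref{eq:CL} and (3), from (1), and from (4), we obtain respectively
\begin{align*}
\Delta_\omega f&\ge-1-CT^\alpha e^f-\tr_\omega S,\\
-\Delta_\omega(\varphi-\Psi)&\ge-2+(1-CT^{-\alpha})e^f+\tr_\omega S,\\
-\Delta_\omega(\rho-R)^2&\ge-Ce^f .
\end{align*}
Since \(A\ge T^{2\alpha}\ge1\), these combine to give
\[\Delta_\omega H\ge A(1-CT^{-\alpha})e^f-2A-1 ,\]
with \(C\) independent of \(R\). At almost maximum points \(\Delta_\omega H\le o(1)e^f\). So \(e^f\le2+CT^{-\alpha}\) at these points, and hence
\[H\le\log2+CT^{-\alpha}+A\delta\]
there. On \(\p K\), the choice of \(A\) gives
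\[H\le M(R+1)+A\delta-AT^{-\alpha}\le A\delta .\]
By Lemma \ref{lem:max}, the first of these two bounds holds on all of \(K\setminus\Sigma\). On the level set \(\{\rho=R\}\) we have \(H\ge f-A\delta\). Therefore
\begin{equation}\label{eq:recursion}
\sup_{\rho=R}f\le\log2+Ce^{-\alpha R}+Ce^{-2\alpha R}M(R+1).
\end{equation}

If \(M(R)=O(e^{sR})\), then \eqref{eq:recursion} shows that \(M(R)=O(e^{s'R})\) with \(s'=\max\{s-2\alpha,0\}\). Starting from \(s=1\), we find after finitely many steps that \(M\) is bounded. One more application of \eqref{eq:recursion} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(x_1,x_2\) be the eigenvalues of \(g\) with respect to \(\omega\). By (2) and Proposition \ref{prop:C0}, \(x_1x_2=1+O(\tau^{-\alpha})\). By Proposition \ref{prop:C2}, \(x_1+x_2\le2+C\tau^{-\alpha}\). So \((x_1-x_2)^2\le C\tau^{-\alpha}\), and
\[\omega=(1+O(\tau^{-\alpha/2}))\,g\quad\text{on }U\setminus\Sigma .\]
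The theorem follows from (5), with exponent \(\alpha_0/6\). The estimates extend by continuity across the components of \(\Sigma\) that are not in \(B\).
\end{proof}

\section{General picture}\label{sec:general}

\subsection{The boundary of the klt polytope}
For lines through the origin, the klt weights form the polytope \(\{0<\mu_j<1,\ \sum\mu_j<2\}\) of \cite[Section 6.1]{dBE}. Its log canonical boundary consists of the face \(\sum\mu_j=2\), the faces \(\mu_j=1\), and their intersections. These are the three cases of Corollary \ref{cor:lines}, and they correspond to the types \(1\), \(0\) and \(2\). Every such germ occurs on a canonically polarized pair: take the lines in \(\mathbf{CP}^2\) and add a general curve of large degree with coefficient \(1/2\).

\begin{proof}[Proof of Corollary \ref{cor:lines}]
In case (ii) the pair is already dlt near the origin, and \(D=L_1\) has type \(0\). In the other two cases we blow up the origin. The exceptional curve \(E\) has coefficient \(\sum\mu_j-1=1\) and self-intersection \(-1\). The lines become disjoint fibres of \(\mathcal O(-1)\), so each special point has the single branch \(a_0=0\).

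In case (i), \(E\) has type \(1\) and \(t_E=-\log\|\cdot\|^2\). By \eqref{eq:ans2}, the model in Theorem \ref{thm:main}(a) is asymptotic to \(g^\circ=-3\,\dd\log t_E\).

In case (iii), \(E\) has type \(2\) and meets the strict transform of \(L_1\), which has type \(0\). Equation \eqref{eq:lambda} gives \(\lambda_E=1/2\). Hence
\[\sigma_E=4\prod_{j\ge2}|\xi-c_j|^{-2\mu_j}|d\xi|^2 .\]
In the chart \((z,\xi)\) we can take \(t_E=-\log|z|^2\), which has the pole prescribed by Lemma \ref{lem:data}. This gives the first formula. The coordinates at the node are \(w\) and \(z/w\) up to units. In these coordinates \(Q=\frac12t(t+2t')\), and the two factors correspond to \(w\) and \(z^2/w\).
\end{proof}

\subsection{Higher dimensions}
Sections \ref{sec:apriori} and \ref{sec:conv} rely on the dimension only in minor ways. The real restriction is in Proposition \ref{prop:approx}, where we used that the components of \(D\) carry explicit metrics and that the equation at a node is solved by a quadratic form. In higher dimensions one would need singular K\"ahler-Einstein metrics on the strata and a real Monge-Amp\`ere equation on the cone over the dual complex. We do not address this, nor the optimal value of \(\alpha\) in Theorem \ref{thm:main}.

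\end{document}
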